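\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{setting}[1]{\begin{quote}\small\textbf{#1.} }{\end{quote}}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bD}{\mathbf D}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\new}{\mathrm{new}}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\ve}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
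\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Fluctuations of slopes of modular forms and the ghost series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33 (11F85, 11A63)}

\begin{document}

\begin{abstract}
Bergdall and Pollack found the leading term in the growth of the slopes of a ghost series, and showed that these slopes form finitely many arithmetic progressions at weights outside the closure of the integers. We determine the second term at weights inside that closure. We do so both for ghost series and for the true slopes of $U_p$, with no condition on the prime, the tame level, or the residual representation. At integer weights the deviation from the leading term has exact maximal order $\log i$ and obeys a central limit theorem with an explicit variance. In particular, the slopes of $T_p$ have Gaussian fluctuations around Gouv\^ea's distribution. We also prove that at no weight in the closure of the integers are the slopes a finite union of arithmetic progressions.
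\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a level $N$ prime to $p$. The ghost series of Bergdall and Pollack \cite{BP1,BP2} is a power series, built from dimensions of spaces of cuspforms, which under a regularity hypothesis should have the same slopes as $U_p$ on overconvergent cuspforms. Two theorems about its slopes $s_1(k)\le s_2(k)\le\cdots$ are proved in \cite{BP2}. By \cite[Theorem 3.1]{BP2}, at a classical weight $k$ and outside the range of the $p$-new forms, $s_i(k)$ is a linear function $i/\mu$ up to an error which is $O(\log k)$ below that range and $O(i^{1/2+\ve})$ above it. This gives the distribution predicted by Gouv\^ea \cite{Gou}. By \cite[Theorem 4.2]{BP2}, the slopes form finitely many arithmetic progressions, up to finitely many exceptions, at weights outside the closure of the integers.

Liu, Truong, Xiao and Zhao \cite{LTXZ1,LTXZ2} have since proved the ghost conjecture for $p\ge11$ and absolutely irreducible residual representations $\rhobar$ which are reducible and very generic at $p$. Both theorems therefore hold for the true slopes in that case. Wang \cite{Wang} treats non-generic cases; see also \cite{BP4}. For arbitrary $\rhobar$ the ghost series does not compute the true slopes (see \cite{BP1,BP3}).

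This article has two aims: to identify the error term in \cite[Theorem 3.1]{BP2}, and to do so for the true slopes, for every $p$, $N$ and $\rhobar$. This includes $p=2,3$, Eisenstein $\rhobar$, and $\rhobar$ irreducible at $p$. Our basic result, Theorem \ref{thm:model}, is an explicit formula for $s_i(k)$ whose error is bounded on average. It implies that in each fixed integer weight
\[
s_i(k)=\frac i\mu+O(\log i),
\]
that $O$ cannot be replaced by $o$, and that for $1\le i\le n$ the numbers
\[
\frac{s_i(k)-i/\mu}{\sqrt{\frac23\log_pn}}\quad(p\text{ odd}),\qquad
\frac{s_i(k)-i/\mu}{\sqrt{\frac43\log_2n}}\quad(p=2)
\]
become distributed like a standard normal variable as $n\to\infty$. There is a similar theorem for the slopes of $T_p$ on $S_k(\Gamma_0(N))$ as $k\to\infty$, in which the variance depends on the base $p$ digits of $k$. We also obtain the converse of \cite[Theorem 4.2]{BP2}.

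As far as we know, the limit theorems and this converse are new even for ghost series, apart from isolated cases where a closed formula is available. The prototype is $p=2$, $N=1$, $k=0$. There Buzzard and Calegari \cite{BC} proved that $s_i=1+2v_2((3i)!/i!)$, and normality follows from Schmid's theorem on the binary digits of multiples \cite{Sch} (see also \cite{DK}). Our proof does not use any case of the ghost conjecture. It does borrow the corank argument of \cite{LTXZ2}, and it adapts the matrix estimate of Liu, Wan and Xiao \cite{LWX} to small discs of weights.

Section \ref{sec:setting} introduces the slopes and their model. The results are stated in Sections \ref{sec:dist} and \ref{sec:ap}, and are deduced there from Theorem \ref{thm:model}. That theorem is proved for ghost series in Section \ref{sec:ghost}, and for cuspforms in Section \ref{sec:forms}, which contains most of the work.

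\subsection*{Notations}
The valuation $v$ on $\Cp$ has $v(p)=1$. We put $\delta=p-1$ for odd $p$ and $\delta=2$ for $p=2$. The symbol $\log_p$ is the real logarithm to base $p$. For real $t$ we write $t_+=\max(t,0)$, $\|t\|=\dist(t,\Z)$ and $\psi(t)=t-\fl t-\frac12$.

\section{The slopes and their model}\label{sec:setting}

Put $h_l=(p-1)p^l$ and $\cK=\varprojlim\Z/h_l\Z$. Through $k\mapsto(z\mapsto z^k)$, this is the closure of the integers in weight space. Fix an integer $k_0$ and let $\cK_0=\{k\in\cK:k\equiv k_0\bmod\delta\}$. Each of the following three settings provides slopes $s_1(k)\le s_2(k)\le\cdots$ for $k\in\cK_0$, and a constant $\mu>0$. Unless we say otherwise, our results apply to all three.

\begin{setting}{Ghost series}
Let $d,d^\new:\Z\to\Z$ satisfy $d(n)=An+O(1)$ and $d^\new(n)=(p-1)An+O(1)$ as $n\to\infty$, with $A>0$, and $d(n)+d^\new(n)\to-\infty$ as $n\to-\infty$. Both examples of \cite{BP2} have this form. Put $k_n=k_0+n\delta$ and
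\[
m_j(k_n)=\min\bigl(j-d(n),\,d(n)+d^\new(n)-j\bigr)_+,\qquad g_j(w)=\prod_n(w-w_{k_n})^{m_j(k_n)},
\]
where the weight coordinate satisfies $v(w_k-w_{k'})=1+v(2)+v(k-k')$. Then $s_i(k)$ is the slope on $[i-1,i]$ of the Newton polygon of $\sum g_j(w_k)t^j$, and $\mu=(p+1)A/\delta$.
\end{setting}

\begin{setting}{$\Gamma_0(N)$-level}
Fix a character $\chi$ modulo $N$ with $\chi(-1)=(-1)^{k_0}$. The $s_i(k)$ are the slopes of $U_p$ on overconvergent cuspforms of weight $k$, tame level $N$ and character $\chi$. Here $\mu=(p+1)[\mathrm{SL}_2(\Z):\Gamma_0(N)]/12$.
\end{setting}

\begin{setting}{$\rhobar$-component}
The $s_i(k)$ are the slopes of $U_p$ on the $\rhobar$-component of the overconvergent cuspforms of weight $k$ and tame level $\Gamma_1(N)$, for any semi-simple $\rhobar$. We define $\mu$ by
\[
\dim S_k(\Gamma_1(N)\cap\Gamma_0(p))_{\rhobar}=\mu k+O(1)\qquad(k\ge2,\ k\equiv k_0\bmod\delta),
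\]
and discard the empty case $\mu=0$. Such a $\mu$ exists by the argument of \cite[\S6]{BP2}. Indeed, if $pN>3$ the group has no element of order $p$, so the $\rhobar$-part of $\dim H^1-\dim H^0$ is additive in the coefficients and is unchanged by reduction modulo $p$. The reduction of $\mathrm{Sym}^{k-2}$ is filtered by $k-1$ characters which repeat with period $p-1$, and the Eisenstein part in characteristic zero has bounded dimension. If $pN\le3$, only one $\rhobar$ occurs.
\end{setting}

In the last two settings we speak of \emph{cuspforms}. The slopes are then those of a Fredholm series over weight space \cite{CM,Buz}, and the classical subspace in weight $k$ has dimension $\mu k+O(1)$.

The formulas are simplest in the variable $\xi=k-1$. For $\xi\in\cK$ let $\lambda(\xi)$ be the number of $l\ge0$ with $\xi\equiv0\bmod h_l$. So $\lambda(\xi)=1+v(\xi)$ if $p-1$ divides $\xi$, and $\lambda(\xi)=0$ otherwise. For real $u>0$ our model for the slope of index $\mu u$ is
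\[
\sigma(\xi,u)=\sum_{x\in\Z}b_x(u)\lambda(\xi-x),\qquad
b_x(u)=\begin{cases}1&2u<x\le(p+1)u,\\-1&\frac{p+1}pu<x\le2u,\\0&\text{otherwise.}\end{cases}
\]
We use it only when $\xi$ is not an integer $x$ with $b_x(u)\neq0$. Counting points of a progression gives $\sigma=\sum_{l\ge0}\sigma_l$, where
\begin{equation}\label{eq:levels}
\sigma_l=\sum_{x\equiv\xi\bmod h_l}b_x(u)=\frac{(p-1)u}{p^{l+1}}
+2\psi\Bigl(\frac{2u-\xi}{h_l}\Bigr)-\psi\Bigl(\frac{(p+1)u-\xi}{h_l}\Bigr)-\psi\Bigl(\frac{(p+1)u-p\xi}{h_{l+1}}\Bigr).
\end{equation}
The linear terms add up to $u$.

\begin{lemma}\label{lem:elem}
Let $\xi\in\cK$.
\begin{enumerate}
\item Let $Y$ be a set of integers in an interval of length $D$, and let $x_0\in Y$ maximize $\lambda(\xi-x)$. For each $l\geq0$, at most $D/h_l$ elements $x\ne x_0$ of $Y$ have $\lambda(\xi-x)>l$.
\item If $\xi\notin\Z$, there are infinitely many $K$ such that every integer congruent to $\xi$ modulo $h_K$ has absolute value at least $h_{K-1}/2$.
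\end{enumerate}
\end{lemma}

\begin{proof}
The elements in (a) are congruent to $x_0$ modulo $h_l$. If (b) fails, then for all large $K$ there is $t_K\equiv\xi\bmod h_K$ with $|t_K|<h_{K-1}/2$. Since $|t_{K+1}-t_K|<h_K$, the sequence $t_K$ is constant, and $\xi\in\Z$.
\end{proof}

\section{Distributions of slopes}\label{sec:dist}

\subsection{Statement of results}

\begin{theorem}\label{thm:model}
There is a constant $C$, depending only on the setting, with the following property. Let $k\in\cK_0$, $\xi=k-1$, $\Lambda\ge1$ and $u\ge C\Lambda$. Assume that
\begin{itemize}
\item[(i)] $\lambda(\xi-x)\le\Lambda+\dist\bigl(x,\{\frac{p+1}pu,\,2u,\,(p+1)u\}\bigr)^{1/2}$ for all integers $x$ with
\[
\tfrac{p+1}p(u-C\Lambda)<x\le(p+1)(u+C\Lambda);
\]
\item[(ii)] $\lambda(x)\le\Lambda+|x-u|^{1/2}$ for all integers $x\ge1$.
\end{itemize}
Then $|s_{\lceil\mu u\rceil}(k)-\sigma(\xi,u)|\le C\Lambda$.
\end{theorem}

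In an integer weight the hypotheses fail only for a proportion $O(p^{-\Lambda})$ of all $u$ (Lemma \ref{lem:rare}). The first consequence is the true size of the error in \cite[Theorem 3.1]{BP2}.

\begin{theorem}\label{thm:log}
Let $k\in\cK_0$ be an integer.
\begin{enumerate}
\item Uniformly in $i$ and $k$ we have $s_i(k)=i/\mu+O(\log(i+|k|+1))$, unless $k\ge2$ and $i/\mu$ lies within $O(\log k)$ of the interval $[\frac k{p+1},\frac{pk}{p+1}]$.
\item For fixed $k$,
\[
\limsup_{i\to\infty}\frac{s_i(k)-i/\mu}{\log_pi}\ge1\qquad\text{and}\qquad\liminf_{i\to\infty}\frac{s_i(k)-i/\mu}{\log_pi}\le-1.
\]
\end{enumerate}
\end{theorem}

The interval in (a) is the range of the $p$-new forms. To describe the typical error, put
\[
\cV(k,X)=\sum_{1\le p^l\le X}\nu_p\Bigl(\Bigl\|\frac{k-1}{2p^l}\Bigr\|\Bigr),\qquad
\nu_p(t)=\begin{cases}\frac23-\frac{2(p-3)}{p-1}t+4t^2&p\text{ odd},\\[2pt]\frac43+t-t^2&p=2.\end{cases}
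\]
This makes sense for all $k\in\cK$. As $\nu_p\ge\frac5{12}$ on $[0,\frac12]$, we have $\cV(k,X)\asymp\log X$ uniformly in $k$.

\begin{theorem}\label{thm:clt}
Let $(k,X)$ run through a sequence with $k\in\cK_0$ and $X\to\infty$, such that
\begin{equation}\label{eq:D}\tag{D}
\lambda(k-1-x)\le\log_pX+O(\log\log X)\quad\text{for all integers }\sqrt X<x<(p+1)X.
\end{equation}
If $i$ is chosen uniformly from $1\le i\le\mu X$, then
\[
\frac{s_i(k)-i/\mu}{\sqrt{\cV(k,X)}}
\]
converges in distribution to a standard normal variable.
\end{theorem}

Condition \eqref{eq:D} holds when $k$ is a fixed integer. Then $\cV(k,X)=\nu_p(0)\log_pX+O(1)$, which gives the statement in the introduction. It also holds when $k\to\infty$ through the integers and $X=(k-1)/(p+1)$. This case refines Gouv\^ea's distribution.

\begin{corollary}\label{cor:Tp}
Let $p\nmid N$ be arbitrary, and let $t_1\le\dots\le t_d$ be the valuations of the eigenvalues of $T_p$ on $S_k(\Gamma_0(N))$. As $k\to\infty$ through even integers, $t_i=\frac id\cdot\frac k{p+1}+O(\log k)$ for all but $O(\log k)$ values of $i$, and the numbers
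\[
\cV(k,k)^{-1/2}\Bigl(t_i-\frac id\cdot\frac k{p+1}\Bigr)\qquad(1\le i\le d)
\]
become equidistributed for the standard normal law.
\end{corollary}

\begin{proof}
We may fix $k$ modulo $\delta$. We have $d=\mu k/(p+1)+O(1)$, and the slopes of $T_p$ and of $U_p$ below $(k-2)/2$ agree. By Theorem \ref{thm:log}(a), $t_i=s_i(k)$ for all but $O(\log k)$ indices. Now apply Theorems \ref{thm:log} and \ref{thm:clt}.
\end{proof}

The next corollary says that, with no regularity hypothesis, the ghost conjecture holds in integer weights up to an error which is bounded on average.

\begin{corollary}\label{cor:mean}
Let $s_i(k)$ be slopes of cuspforms, and let $s^G_i(k)$ be those of a ghost series with the same $k_0$ and $\mu$. Then
$\limsup_{n\to\infty}\frac1n\sum_{i\le n}|s_i(k)-s_i^G(k)|$
is bounded independently of the integer $k\in\cK_0$.
\end{corollary}

\begin{remark}
Some indices must be excluded in Corollary \ref{cor:Tp}, because forms with complex multiplication can have $a_p=0$. We do not determine the least possible number of exceptions, nor the exact values of the two limits in Theorem \ref{thm:log}(b).
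\end{remark}

In the rest of this section we assume Theorem \ref{thm:model}.

\subsection{Proof of Theorem \ref{thm:log}}
For (a), take $u=i/\mu$ and $\Lambda=c\log(u+|k|+2)$ with $c$ large. Suppose first that $u\ge C\Lambda$. A non-zero integer $x$ has $\lambda(x)\le1+\log_2|x|$. Hence (ii) holds, and so does (i) unless $\xi$ itself lies in the range of $x$ there, which is the excluded case. Moreover $\sigma_l=0$ for $l\ge\Lambda$, so $\sigma(\xi,u)=u+O(\Lambda)$ by \eqref{eq:levels}. If instead $u<C\Lambda$, then $u=O(\log(|k|+2))$, and we bound $s_i(k)$ by a later slope, of index $O(\log(|k|+2))$, to which the first case applies.

For (b), let $L\to\infty$ and put $M=\fl{\sqrt L}$ and $u=h_L/(p+1)\pm h_M$. Each of $u$, $\frac{p+1}pu$, $2u$ and $(p+1)u$ is at distance $\gg h_M$ from $h_{2M}\Z$. Since $L=o(h_M^{1/2})$, conditions (i) and (ii) hold with $\Lambda=2M$. Consider \eqref{eq:levels} for $2M\le l<L$. The last two terms together contribute $\pm1+O(p^{M-l})$. The second term is $(-1)^{L-l}2\psi(\frac2{p+1})+O(p^{M-l})$, and these cancel in pairs. Also $\sigma_l=0$ for $l>L$. Thus $s_{\lceil\mu u\rceil}(k)=u\pm L+O(\sqrt L)$.\qed

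\subsection{The exceptional indices}

\begin{lemma}\label{lem:rare}
Assume \eqref{eq:D}, and let $1\le\Lambda=O(\log X)$. The set of $u\in[2\sqrt X,X-\sqrt X]$ for which \textup{(i)} or \textup{(ii)} fails has measure $O(Xp^{-\Lambda})+O(\log^3X)$, where the first constant depends only on $p$. It is empty if $\Lambda$ is a large multiple of $\log X$.
\end{lemma}

\begin{proof}
For large $X$, only $x<(p+1)X$ can cause a failure, and the relevant value $l$ of $\lambda$ is $O(\log X)$. There are $O(1+Xp^{-l})$ such $x$ for each $l>\Lambda$. Each excludes a set of $u$ of measure $O((l-\Lambda)^2)$. Now sum over $l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mean}]
By the lemma, the least integer $\Lambda$ satisfying (i) and (ii) has bounded mean on $[2\sqrt X,X-\sqrt X]$ as $X\to\infty$. Both slopes of index $\lceil\mu u\rceil$ lie within $C\Lambda$ of $\sigma(\xi,u)$. The remaining $O(\sqrt X)$ indices are negligible by Theorem \ref{thm:log}(a).
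\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}
Let $u$ be uniform in $[2\sqrt X,X-\sqrt X]$. By Theorem \ref{thm:model} and Lemma \ref{lem:rare} with $\Lambda=\log\log X$, it is enough to treat $\sigma(\xi,u)-u$. Put $L=\fl{\log_pX-\log\log X}$ and
\[
\Psi_{a,b}(u)=\sum_{l=0}^L\psi\Bigl(\frac{au-b}{h_l}\Bigr),\qquad S=2\Psi_{2,\xi}-\Psi_{p+1,\xi}-\Psi_{p+1,p\xi}.
\]
In $S$ we may replace $\xi$ by an integer congruent to it modulo $h_{L+2}$. If $p=2$ we also replace $\Psi_{2,\xi}$ by $\Psi_{1,\xi/2}$. This changes $S$ by $O(1)$ and makes every multiplier $a$ prime to $p$. By \eqref{eq:levels} and \eqref{eq:D}, $\sigma(\xi,u)-u=S(u)+O(\log L)$. The function $S$ has period $h_L=o(X)$, so we may take $u=h_L\theta$ with $\theta$ uniform in $[0,1)$. Its mean is then zero.

We compute the variance. Let $B(t)=\|t\|^2-\|t\|+\frac16$. Suppose that $a,a'$ are prime to $p$, that $g=\gcd(a,a')$, and that $l\le l'$. The Fourier series of $\psi$ shows that the covariance of $\psi((au-b)/h_l)$ and $\psi((a'u-b')/h_{l'})$ is
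\begin{equation}\label{eq:cov}
\frac{g^2}{2aa'p^{l'-l}}\,B\Bigl(\frac{ab'-a'b}{gh_l}\Bigr).
\end{equation}
Hence that of $\Psi_{a,b}$ and $\Psi_{a',b'}$ is
\[
\frac{p+1}{p-1}\cdot\frac{g^2}{2aa'}\sum_{l\le L}B\Bigl(\frac{ab'-a'b}{gh_l}\Bigr)+O(1).
\]
Write $t_l=\|\xi/2p^l\|$. Up to $O(1)$, the variance of $S$ is therefore
\[
\sum_{l\le L}\Bigl(\frac{p+1}{2(p-1)}+\frac{p+1}{p-1}B(2t_l)-\frac8{p-1}B(t_l)\Bigr)\quad(p\text{ odd}),\qquad
\sum_{l\le L}\Bigl(\frac32-B(t_l)\Bigr)\quad(p=2).
\]
In both cases the summand is $\nu_p(t_l)$. So the variance is $\cV(k,X)+O(\log L)$.

Normality follows by Bernstein's method of blocks. Write $S=\sum_{j=0}^LS_j(p^j\theta)$, where the $S_j$ have period $1$, mean zero and uniformly bounded variation. Let $w=\lceil4\log_2L\rceil$, and replace each $S_j$ by its averages on the intervals $[ap^{-w},(a+1)p^{-w})$. This changes each term by $O(L^{-2})$ in the mean square norm, and the $j$-th term now depends only on the digits $j+1,\dots,j+w$ of $\theta$. Divide the indices into blocks of length about $L^{1/3}$, separated by gaps of length $w$. By \eqref{eq:cov}, the sum over the gaps has variance $o(L)$. The block sums are independent, centered and $O(L^{1/3})$, and their total variance is asymptotic to $\cV(k,X)\asymp L$. Lindeberg's theorem finishes the proof.\qed

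\section{Arithmetic progressions}\label{sec:ap}

\begin{theorem}\label{thm:ap}
For no $k\in\cK_0$ do the slopes $s_i(k)$ form a finite union of arithmetic progressions, even up to finitely many exceptions.
\end{theorem}

\begin{proof}
Condition \eqref{eq:D} holds along some sequence $X\to\infty$. This is clear if $k\in\Z$, and otherwise we take $X=h_{K-1}/(2p+2)$ with $K$ as in Lemma \ref{lem:elem}(b). If the slopes formed finitely many progressions, then $s_i(k)=ci+O(1)$ for some $c$. The quotient in Theorem \ref{thm:clt} would tend in probability to $0$ or $\pm\infty$, a contradiction.
\end{proof}

\begin{setting}{Ghost series}
Under the axioms of \cite{BP2}, the slopes do form such a union at every other weight in the component \cite[Theorem 4.2 and Remark 4.4]{BP2}. So the set of weights found there is exactly the set where the conclusion holds.
\end{setting}

\section{Ghost slopes}\label{sec:ghost}

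We prove Theorem \ref{thm:model} for a ghost series. Put $i=\lceil\mu u\rceil$, $\sigma=\sigma(\xi,u)$ and
\[
y_j=v(g_j(w_k))=\sum_{x\equiv\xi\bmod\delta}m_j(x+1)\bigl(\lambda(\xi-x)+v(2)\bigr).
\]
The difference $m_j(x+1)-m_{j-1}(x+1)$ lies in $\{0,\pm1\}$, and equals $b_x(j/\mu)$ except when $x$ is within $O(1)$ of one of the three endpoints. For $p=2$ the extra term $v(2)$ accounts, up to $O(1)$, for the integers $x\not\equiv\xi\bmod2$ in the definition of $\sigma$. So (i) and Lemma \ref{lem:elem}(a) give $y_j-y_{j-1}=\sigma+O(\Lambda)$ for $|j-i|\le3\Lambda$, and hence
\begin{equation}\label{eq:ghost-upper}
y_j=y_i+(j-i)\sigma+O(\Lambda^2)\qquad(|j-i|\le3\Lambda).
\end{equation}

Now let $j$ be arbitrary and put $D=|j-i|$. We have
\[
y_j-y_i-(j-i)(y_i-y_{i-1})=\sum_xe_x\bigl(\lambda(\xi-x)+v(2)\bigr),
\]
where $e_x$ is the same combination of the multiplicities at $x+1$. Always $e_x\ge-2D$. Moreover $e_x\ge0$ unless $x$ is in the range of (i) and $|x-2u|\le2D/\mu+O(1)$, since the multiplicity is a convex function of $j$ on each side of its peak.

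Write $\lambda=\min(\lambda,12)+(\lambda-12)_+$. By \eqref{eq:levels}, the first part, with $v(2)$, contributes $(1-p^{-12})D^2/2\mu+O(D)$. By (i) and Lemma \ref{lem:elem}(a), the second contributes at least $-2D\bigl(\Lambda+O(1+\sqrt D)+4D/\mu h_{11}\bigr)$. Therefore
\[
y_j-y_i-(j-i)\sigma\ge\frac{D^2}{4\mu}-O(D\Lambda+D^{3/2})\ge-O(\Lambda^2)
\]
for all $j$. With \eqref{eq:ghost-upper}, this puts the Newton polygon within $O(\Lambda^2)$ of a line of slope $\sigma$ on $[i-2\Lambda,i+2\Lambda]$. By convexity $s_i(k)=\sigma+O(\Lambda)$.\qed

\section{Slopes of cuspforms}\label{sec:forms}

We now prove Theorem \ref{thm:model} for cuspforms, and begin with a sketch. In weight $y+1$, about $\mu y$ slopes lie below $y$, because those slopes are classical. We transport this count to a $p$-adically close weight $\xi+1$. The threshold moves with the weight: it is the valuation of a rational function, which is about $y$ at $y$ and about $\sigma(\xi,y)$ at $\xi$. To see that no slope crosses the threshold, we evaluate a Fredholm determinant along it and divide by a ghost coefficient. The quotient is bounded on a large affinoid and is not small at $y$. By the Schwarz lemma it has no zero near $y$.

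Fix $\xi_0$ with $\xi_0+1\in\cK_0$, and an integer $m\ge11$. If $\xi_0\in\Z$ we require that $h_m>2(p+1)(|\xi_0|+1)$. Let
\[
\bD=\{\eta\in\Cp:v(\eta-\xi_0)\ge m\},\qquad z^\eta=z^{\xi_0}\exp((\eta-\xi_0)\log z)\quad(z\in\Z_p^\times).
\]
The $\xi\in\cK$ with $\xi\equiv\xi_0\bmod h_m$ are points of $\bD$. We call the positive integers among them \emph{classical}. Let $P(\eta,t)$ be the Fredholm series of $U_p$ on our space of cuspforms in weight $\eta+1$. Until \S\ref{sub:end}, implied constants depend only on the space, $\xi_0$ and $m$.

\subsection{A matrix for $U_p$}
Let $\Sigma$ be the set of non-singular $\gamma=\mat abcd\in M_2(\Z_p)$ with $a$ a unit and $c,d\in p\Z_p$. Such a matrix defines an operator on $\mathcal A=\mathcal O(\bD)\langle z\rangle$,
\[
(f|\gamma)(z)=a^{\eta-1}\sum_{j\ge0}\binom{\eta-1}j\Bigl(\frac{pbz}a\Bigr)^j\cdot f\Bigl(\frac{c/p+dz}{a+pbz}\Bigr),
\]
which is compact by the first paragraph of the proof of Lemma \ref{lem:hodge} below. At a classical $\eta=x$ it preserves the space $\cP_x$ of polynomials of degree less than $x$. Evaluation at the column vector $(1,pz)$ identifies the binary forms of degree $x-1$ with $\cP_x$, and $|\gamma$ with linear substitution. So all of $\mathrm{GL}_2(\mathbf Q_p)$ acts on $\cP_x$ on the right.

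\begin{lemma}\label{lem:matrix}
There are integers $r\ge1$ and $R=(p+1)r$, an involution $i\mapsto i^*$ of $\{1,\dots,R\}$ without fixed points, and an $R\times R$ matrix $\bU$ over $\Z[\Sigma]$ with the following properties.
\begin{enumerate}
\item For classical $x$ we have $\bU=(\bT-1)\bW$ on $\cP_x^R$. Here $\bT^2=(p+1)\bT$, the rank of $\bT$ is $rx$, and $\bW$ sends $z^j$ in the $i$-th factor to $(pz)^{x-1-j}$ in the $i^*$-th.
\item For each $\eta\in\bD$, every slope of $P(\eta,t)$ is a slope of $\bP(\eta,t):=\det(1-t\bU\mid\mathcal A^R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a multiple $N'\ge4$ of $N$ prime to $p$. Put $\Gamma=\Gamma_1(N')$ and $\Gamma_0=\Gamma\cap\Gamma_0(p)$, and let $\gamma_0=1,\gamma_1,\dots,\gamma_p$ represent $\Gamma_0\backslash\Gamma$. The group $\Gamma$ is free, so the augmentation ideal $\mathfrak a\subset\Z[\Gamma]$ is a free right $\Z[\Gamma]$-module. Let $r$ be twice its rank. Then $H^1(\Gamma_0,\cP_x)$ is a quotient of $\mathcal M=\Hom_{\Gamma_0}(\mathfrak a,\cP_x)$. The operator
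\[
(\Tr\varphi)(e)=\sum_{j=0}^p\varphi(e\gamma_j^{-1})|\gamma_j
\]
is $p+1$ times a projector onto $\Hom_\Gamma(\mathfrak a,\cP_x)$, which has dimension $rx/2$.

Choose $a,b$ with $pa-N'b=1$. The Atkin--Lehner matrix $W=\mat{pa}b{N'p}p$ normalizes $\Gamma_0$. We have $W=gW_0$, where $W_0=\mat01p0$ and $g=\mat bap{N'}$ lies in the Iwahori subgroup. The elements $1$ and $\gamma_j^{-1}-1$ $(j\ge1)$ form a basis of $\Z[\Gamma]$ over $\Z[\Gamma_0]$. Conjugating the coordinates in this basis by $W$ gives an additive automorphism $\iota$ with $\iota(e\gamma)=\iota(e)W\gamma W^{-1}$ for $\gamma\in\Gamma_0$. It preserves the augmentation, and hence $\mathfrak a$. On $\mathcal M^2$ define
\[
\bW(\varphi_1,\varphi_2)=\bigl((\varphi_2\circ\iota^{-1})|pW^{-1},\ (\varphi_1\circ\iota)|W\bigr),\qquad\bT=\Tr\oplus\Tr,\qquad\bU=(\bT-1)\bW.
\]
Let $(e_i)$ be a basis of $\mathfrak a$ over $\Z[\Gamma_0]$. Identify $\mathcal M^2$ with $\cP_x^R$ by the coordinates $\varphi_1(\iota e_i)|g$ and $\varphi_2(e_i)$. Then $\bW$ exchanges the two halves and applies $W_0$, which sends $z^j$ to $(pz)^{x-1-j}$. For $j\ge1$ the matrices $W\gamma_j$ and $pW^{-1}\gamma_j$ lie in $\Sigma$, and $\Sigma$ is stable under the Iwahori subgroup on both sides. So $\bU$ is given by a matrix over $\Z[\Sigma]$ that is independent of $x$. This proves (a).

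On cohomology, the two components of $\bU$ induce $U_p$ and the product of $U_p$ with a diamond operator. By Eichler--Shimura, every eigenvalue of $U_p$ on $S_{x+1}(\Gamma_0)$ is thus an eigenvalue of $\bU$, up to an element $\zeta$ of a fixed finite group of roots of unity. Cuspidal eigenforms of weight $x+1$ and slope less than $x$ are classical \cite{Col}. Hence $\prod_\zeta\bP(\eta,\zeta t)$ vanishes at all zeros $(x,t)$ of $P$ with $x$ classical and $-v(t)<x$.

These zeros are Zariski dense in $\{P=0\}$, by the usual argument \cite{Che}. Each irreducible component has Zariski open image in $\bD$, so it has a point over a classical $x$. That point has an affinoid neighborhood which is finite over a disc around $x$. The slope is bounded there, while large classical points accumulate at $x$. This proves (b).
\end{proof}

\subsection{An estimate on minors}
Index the monomial basis of $\mathcal A^R$ by pairs $(i,j)$, where $j\ge0$ is the degree. For a finite set $I$ of pairs let $M_I\in\mathcal O(\bD)$ be the principal minor of $\bU$, so that $\bP=\sum_I(-t)^{|I|}M_I$. Put
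\[
\ve=1/h_m,\qquad Q=p^{m+1},\qquad H(j)=j-\fl{j/Q}.
\]
Given an integer $J\ge1$, let $I^\circ$ be the symmetric difference of $I$ and $\{(i,j):j<J\}$. The \emph{distance} of a pair $(i,j)$ is $d=|j+\frac12-J|$. On $\mathcal O(\bD)$ we write $v$ for the Gauss valuation.

The next lemma is modeled on the estimate of \cite{LWX}, with Berthelot's divided powers of level $m$ \cite{Ber} in place of the Mahler basis.

\begin{lemma}\label{lem:hodge}
We have
\[
v(M_I)\ge R\sum_{j<J}H(j)+(|I|-RJ)H(J)+\sum_{I^\circ}\bigl((1-2\ve)d-2\bigr).
\]
\end{lemma}

\begin{proof}
Put $q_j=\fl{j/p^m}!$, so that $v(q_j)=\sum_{l>m}\fl{j/p^l}\le\ve j$. Legendre's formula gives
\begin{equation}\label{eq:pd}
\frac{q_n}{q_sq_{n-s}}\in\Z_p\qquad\text{and}\qquad\binom ns\frac{q_sq_{n-s}}{q_n}\in\Z_p.
\end{equation}
Let $\mathcal B\subset\mathcal A$ be the set of series $\sum a_j(pz)^j/q_j$ with $v(a_j)\ge0$. It is a ring by \eqref{eq:pd}. Among $j$ consecutive factors $\eta-1,\eta-2,\dots$, at least $\fl{j/p^l}$ are divisible by $p^l$ when $l\le m$. So $v(q_j\binom{\eta-1}j)\ge0$, and $1|\gamma\in\mathcal B$ for $\gamma\in\Sigma$. Also $\phi=(c/p+dz)/(a+pbz)$ lies in $\Z_p[[pz]]\subset\mathcal B$.

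For $j=pn+j_0$ with $0\le j_0<p$, set
\[
\mathbf e_j=z^j/q_n,\qquad\mathbf f_j=z^{j_0}(z^p-z)^n/q_n.
\]
The element $\phi^p-\phi$ lies in the ideal $(p,pz)$ of $\Z_p[[pz]]$. The binomial theorem and \eqref{eq:pd} then show that $(\phi^p-\phi)^n/q_n\in\mathcal B$. Hence $\mathbf f_j|\gamma\in\mathcal B$. Since $v(q_j)-v(q_{\fl{j/p}})=\fl{j/Q}$, the coefficient of $\mathbf e_j$ in any element of $\mathcal B$ has valuation at least $H(j)$.

For $j'=j-(p-1)s$, the coefficient of $\mathbf e_{j'}$ in $\mathbf f_j$ is $\pm\binom nsq_{\fl{j'/p}}/q_n$. As $\fl{j'/p}\ge n-s$, its valuation is at least $-v(q_s)\ge-\ve(j-j')$. The inverse of this unitriangular change of basis obeys the same bound.

Thus the matrix of $\bU$ for the $\mathbf e_j$, which has the same principal minors, is a product $A_1A_2$. A row of $A_1$ of degree $j$ has valuation at least $H(j)$, and $A_2$ is triangular with $(j',j)$ entries of valuation at least $-\ve(j-j')$. If $|I'|=|I|$, then $\sum_Ij-\sum_{I'}j=\sum_{I^\circ}d-\sum_{(I')^\circ}d$. So the Cauchy--Binet formula gives
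\[
v(M_I)\ge\sum_IH(j)-\ve\sum_{I^\circ}d.
\]
Finally, $H$ is non-decreasing and $|H(j)-H(J)|\ge(1-\ve)d-2$.
\end{proof}

Let $Z_J$ be the set of classical $x$ with $b_x(J)\ne0$. For any $x$ put
\begin{equation}\label{eq:tent}
\begin{aligned}
n_x(J)&=\min\bigl((p+1)J-x,\ px-(p+1)J\bigr)_+\\
&=((p+1)J-x)_+-(p+1)(2J-x)_++((p+1)J-px)_+.
\end{aligned}
\end{equation}
The following is the corank argument of \cite{LTXZ2} in our situation.

\begin{lemma}\label{lem:corank}
Let $x\in Z_J$, and let $c_x$ be the number of elements of $I^\circ$ with $2d\ge|x-2J|$. Then $M_I$ vanishes at $x$ to order at least $rn_x(J)+b_x(J)(|I|-RJ)-2c_x$.
\end{lemma}

\begin{proof}
Group the indices of degree less than $x$ into couples $\{(i,j),(i^*,x-1-j)\}$. Suppose that $s$ couples meet $I$ in exactly one element. By Lemma \ref{lem:matrix}(a), at $\eta=x$ the corresponding $s$ columns of the $I\times I$ submatrix have rank at most $rx$. So $M_I$ vanishes to order at least $s-rx$.

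Suppose $x>2J$. A couple contained in $I$ has an element of degree at least $(x-1)/2$, and $I$ has exactly $c_x$ elements of such degree. Hence $s\ge|I|-2c_x$. Suppose $x\le2J$. A couple disjoint from $I$ has an element of degree at most $(x-1)/2$, and exactly $c_x$ indices of such degree lie outside $I$. Hence $s\ge Rx-|I|-2c_x$. In both cases we get the stated bound.
\end{proof}

With $\pi_x=(\eta-x)/p^m$, define
\[
G_J=p^{R\sum_{j<J}H(j)}\prod_{x\in Z_J}\pi_x^{rn_x(J)},\qquad
\Delta_J=p^{H(J)}\prod_{x\in Z_J}\pi_x^{b_x(J)},\qquad
F_J(\eta,t)=\frac{\bP(\eta,t)}{G_J(\eta)\,t^{RJ}}.
\]
By \eqref{eq:levels} we have $\sum_{l\le m}\sigma_l=H(J)+O(1)$ at $u=J$. So, for $\xi\equiv\xi_0\bmod h_m$ outside $Z_J$,
\begin{equation}\label{eq:delta-sigma}
v(\Delta_J(\xi))=\sigma(\xi,J)+O(1).
\end{equation}

\begin{proposition}\label{prop:bound}
Let $K\ge1$ and $\eta\in\bD$. If $v(\eta-x)\le K+|x-2J|/8$ for all $x\in Z_J$, and $|v(t\Delta_J(\eta))|\le K$, then $v(F_J(\eta,t))\ge-O(K^2)$.
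\end{proposition}

\begin{proof}
Dividing by $\pi_x$ does not change the Gauss valuation, and $v(\pi_x(\eta))\ge0$. By the last two lemmas, the term of $F_J$ coming from $I$ has valuation at least
\[
\sum_{I^\circ}\Bigl((1-2\ve)d-2-K-2\sum_{x\in Z_J,\ |x-2J|\le2d}v(\pi_x(\eta))\Bigr).
\]
In the inner sum, the $x_0$ nearest to $\eta$ contributes at most $K+d/4$. The others have $v(\eta-x)\le v(x-x_0)$, so together they contribute at most $\sum_{l>m}4d/h_l\le4\ve d$. Each outer summand is therefore at least $d/4-5K$. Only $O(K)$ indices make this negative.
\end{proof}

\subsection{The classical weights}
At $\eta=J$ the bound of Proposition \ref{prop:bound} is attained, up to a constant.

\begin{lemma}\label{lem:classical}
Let $y$ be classical.
\begin{enumerate}
\item $v(\Delta_y(y))=y+O(1)$.
\item If $-v(t)$ is not a slope of $\bP(y,\cdot)$, then $v(F_y(y,t))\le O(1)$.
\item If $\tau<y$ and $\tau=y+O(1)$, then $P(y,\cdot)$ has $\mu y+O(1)$ slopes less than $\tau$.
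\end{enumerate}
\end{lemma}

\begin{proof}
The valuation $v(\pi_x(y))$ counts the $l>m$ with $h_l\mid x-y$. Thus
\[
v(\Delta_y(y))-H(y)=\sum_{l>m}\bigl(\fl{y/h_{l-1}}-2\fl{y/h_l}+\fl{y/h_{l+1}}\bigr)=\fl{y/h_m}-\fl{y/h_{m+1}},
\]
which is $y/Q+O(1)$. This proves (a).

Put $\Phi(h)=\sum_{i\ge1}(y-hi)_+=y^2/2h-y/2+O(h)$. By \eqref{eq:tent},
\[
\sum_{i\ge1}n_{y+h_li}(y)=p\Phi(h_{l-1})-(p+1)\Phi(h_l)+\Phi(h_{l+1}).
\]
The sum over $l>m$ telescopes, and $\sum_{j<y}\fl{j/Q}=\Phi(Q)$. Hence
\[
v(G_y(y))=R\binom y2+r\bigl(p\Phi(h_m)-\Phi(h_{m+1})-(p+1)\Phi(Q)\bigr)=R\binom y2+ry+O(1).
\]
By Lemma \ref{lem:matrix}(a), the determinant of $\bU$ on $\cP_y^R$ has valuation exactly $R\binom y2+ry$. Now $v(\bP(y,t))$ is the sum of $\min(0,s+v(t))$ over all slopes $s$. This is at most the sum of $s+v(t)$ over the $Ry$ slopes on $\cP_y^R$, and (b) follows.

In (c), the slopes less than $\tau$ are classical \cite{Col}. For large $y$, the classical slopes $s\ge\tau$ come from $p$-old forms and are paired with the slopes $y-s=O(1)$. The number of those is bounded, since $P$ is entire in $t$ over the affinoid $\bD$.
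\end{proof}

\subsection{Moving the weight}

\begin{proposition}\label{prop:move}
For infinitely many integers $V>m$ there is a constant $C_0$ with the following property. Let $\xi\equiv\xi_0\bmod h_{V+2}$, and let $y\ge C_0$ be an integer with $y\equiv\xi_0+h_V\bmod h_{V+1}$. Assume that
\begin{equation}\label{eq:good}
\lambda(\xi-x),\ \lambda(y-x)\le\max\Bigl(2V,\frac{|x-2y|}{32}\Bigr)\quad\text{for }\ \tfrac{p+1}p(y-C_0)<x\le(p+1)(y+C_0).
\end{equation}
Then there are an integer $J$ and a real $\tau$ such that
\[
|J-y|\le C_0,\qquad|\tau-\sigma(\xi,J)|\le C_0,\qquad\bigl|\#\{i:s_i(\xi+1)<\tau\}-\mu y\bigr|\le C_0.
\]
\end{proposition}

\begin{proof}
Implied constants in this proof are independent of $V$, and $y$ is large in terms of $V$. We distinguish Case A, where $\xi_0\notin\Z$, from Case B, where $\xi_0\in\Z$. In Case B one classical point $x_*$ near $2y$ is always too close to $\xi$ for Proposition \ref{prop:bound}. We will cancel the resulting pole by using two thresholds at once.

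\smallskip\noindent\emph{Step 1: the affinoids.}
In Case A, take a large $K\geq m$ as in Lemma \ref{lem:elem}(b) for $\xi_0$, and put $V=K^3$, $J=y$ and $Y=Z_y$. In Case B, take $K=m$ and any large $V$. With $\ell=y-\xi_0$, put
\begin{gather*}
J=\ell+\min(\xi_0,-1),\qquad J'=\ell+\max(\xi_0,0),\\
x_1=\xi_0+\tfrac{p+1}p\ell,\qquad x_*=\xi_0+2\ell,\qquad x_2=\xi_0+(p+1)\ell,
\end{gather*}
and $Y=(Z_J\cup Z_{J'})\setminus\{x_*\}$. One of $J,J'$ equals $y$. By the choice of $m$, the points $x_1$, $x_*$, $x_2$ are the only classical points in $(\theta J,\theta J']$ for $\theta=\frac{p+1}p$, $2$, $p+1$ respectively.

Write $d_x=|x-2y|$ and $B_x=\{v(\eta-x)>K+d_x/8\}$, and let $\overline B_x$ be the corresponding closed disc. Put
\[
\Omega=\bD\setminus\bigcup_{x\in Y}B_x,\qquad
\Omega'=\{\eta:v(\eta-\xi_0)\ge V,\ v(\eta-x)\le K+d_x/32\text{ for }x\in Y\}.
\]
In Case B we add the condition $v(\eta-x_*)\le V+1$ to the definition of $\Omega'$. Both sets are connected affinoids, and $\Omega'\subset\Omega$. In Case B we have $|x_*-2y|=|\xi_0|<h_m/2$, so
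\begin{equation}\label{eq:far}
x\in Y,\quad m\le e\le v(x-x_*),\quad e\in\Z\quad\Longrightarrow\quad d_x\ge h_e/2>64e.
\end{equation}
In particular $x_*$ lies in no $\overline B_x$, and $v(\eta-x_*)=O(\log d_x)$ on $\overline B_x$.

We claim that $\xi,y\in\Omega'$. In Case B, $v(y-x_*)=V$ and $v(\xi-x_*)=V+v(2)$, as required. Suppose that $\eta\in\{\xi,y\}$ and $x\in Y$ have $e:=v(\eta-x)>K+d_x/32$. By \eqref{eq:good}, $e<2V$, so $d_x<64V$. In Case A we get $2y-x\equiv\xi_0\bmod h_K$, so $d_x\ge h_{K-1}/2$, which is absurd for large $K$. In Case B, \eqref{eq:far} gives $d_x>64\min(e,V)\ge32e$, which is again absurd.

\smallskip\noindent\emph{Step 2: a bounded function.}
Let $c$ be a rational number, large but $O(1)$. For $a\in\Cp$ with $v(a)=-c$, put $\alpha=a\Delta_J$. For a suitable $c$ we will construct analytic functions $\cR_a$ on $\Omega$ such that:
\begin{itemize}
\item[(1)] $v(\alpha(y))=y+O(1)$, $v(\alpha(y))<y$, and $v(\cR_a(y))\le O(1)$;
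\item[(2)] $v(\cR_a)\ge-O((K+\log(2+d_x))^2)$ on $\Omega\cap\overline B_x$ for $x\in Y$, and $v(\cR_a)\ge-O(K^2)$ on $\Omega$ outside one open residue disc of $\bD$;
\item[(3)] if $\eta\in\Omega'$ and $v(\alpha(\eta))$ is a slope of $\bP(\eta,\cdot)$, then $\cR_a(\eta)=0$ for some $a$ of valuation $-c$.
\end{itemize}
In Case A take $\cR_a(\eta)=F_y(\eta,1/\alpha(\eta))$, and choose $c$ so that $v(\alpha(y))$ is less than $y$ and is not a slope of $\bP(y,\cdot)$. Then (1) is Lemma \ref{lem:classical}, (2) is Proposition \ref{prop:bound}, and (3) is clear.

In Case B we first compare $J$ with $J'$. We have
\begin{equation}\label{eq:ratio}
\frac{\Delta_{J'}}{\Delta_J}=p^{O(1)}\frac{\pi_{x_1}\pi_{x_2}}{\pi_{x_*}^2}.
\end{equation}
By \eqref{eq:tent}, $G_{J'}/(G_J\Delta_J^{R(J'-J)})$ is also $p^{O(1)}$ times a monomial in these three functions with bounded exponents. Its total degree is $r((p+1)x_*-px_1-x_2)=0$. At $y$ all three functions have valuation $V+O(1)$. Therefore $\Delta_J(y)$ and $\Delta_{J'}(y)$ both have valuation $y+O(1)$, and Lemma \ref{lem:classical}(b) holds for both $F_J$ and $F_{J'}$ when $v(t)=-y+O(1)$.

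The function $\Delta_J$ has a simple zero at $x_*$, and $\Delta_{J'}$ has a simple pole there. We claim that
\[
\omega:=p^{x_*-1}/(\Delta_J\Delta_{J'})(x_*)
\]
has valuation $O(1)$. (This is a weak form of the ghost duality of \cite{LTXZ1}.) The exponent of $\pi_x$ in $\Delta_J\Delta_{J'}$ is $2$ on $(x_*,x_2)$, $1$ at $x_2$, $-2$ on $(x_1,x_*)$, and $-1$ at $x_1$. Also $x_2-x_*=(p-1)\ell=p(x_*-x_1)$. Let $N_l$ count the multiples of $h_l$ in $(0,(p-1)\ell]$, with interior points counted twice. Then
\[
v\bigl((\Delta_J\Delta_{J'})(x_*)\bigr)=H(J)+H(J')+\sum_{l>m}(N_l-N_{l+1})=2\ell\Bigl(1-\frac1Q\Bigr)+N_{m+1}+O(1).
\]
This is $2\ell+O(1)=x_*+O(1)$, as claimed.

Put $\beta=\omega\Delta_{J'}/a$, so that $\alpha\beta$ is independent of $a$ and equals $p^{x_*-1}$ at $x_*$. Define
\[
\cR_a=\det\Bigl(1+\frac{\bU}\beta-\frac{\bU^2}{\alpha\beta}\Bigr)\cdot\frac{\alpha^{RJ}\beta^{RJ'}}{G_JG_{J'}}.
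\]
The determinant is analytic on $\Omega$. The second factor has only one pole there, at $x_*$, of order
\[
R(J'-J)+r((p+1)J-x_*)+r(px_*-(p+1)J')=r(p-1)x_*.
\]
At $x_*$ the operator in the determinant is $1-p^{1-x_*}\bU^2$. The subspace $\ker\bT\cap\ker\bT\bW$ of $\cP_{x_*}^R$ is stable under $\bW$, and $\bU=-\bW$ on it. As $\bW^2=p^{x_*-1}$, the operator kills this subspace, whose dimension is at least $Rx_*-2rx_*=r(p-1)x_*$. The determinant vanishes to at least this order. So $\cR_a$ is analytic on $\Omega$.

For $\eta\ne x_*$, let $\rho,\rho'$ be the roots of $\rho^2-\alpha\rho-\alpha\beta=0$, with $v(\rho)\le v(\rho')$. The determinant equals $\bP(\eta,1/\rho)\bP(\eta,1/\rho')$. Since $\rho\rho'=-\alpha\beta$,
\begin{equation}\label{eq:resultant}
\cR_a=\pm F_J(\eta,1/\rho)\,F_{J'}(\eta,1/\rho')\,(\rho/\alpha)^{R(J'-J)}.
\end{equation}
If $v(\alpha)\le v(\beta)$, the roots have valuations $v(\alpha)$ and $v(\beta)$. Otherwise both have valuation $v(\alpha\beta)/2$.

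On $\Omega'$ we have $v(\pi_{x_1}\pi_{x_2}/\pi_{x_*}^2)\ge-3$. By \eqref{eq:ratio} we can choose $c=O(1)$ so that $v(\alpha)<v(\beta)$ on $\Omega'$, $v(\alpha(y))<y$, and neither $v(\alpha(y))$ nor $v(\beta(y))$ is a slope of $\bP(y,\cdot)$. Then \eqref{eq:resultant} and the comparison of $J$ with $J'$ give (1).

Suppose that $\eta\in\Omega$ and $v(\eta-x_*)\le K'$, with $K'\ge K$. By \eqref{eq:ratio}, $v(\alpha)-v(\beta)\le O(K')$, so $v(\rho/\alpha)$ and $v(\rho'/\beta)$ are $O(K')$. Proposition \ref{prop:bound} and \eqref{eq:resultant} give $v(\cR_a(\eta))\ge-O(K'^2)$. With \eqref{eq:far}, this proves (2).

Finally, let $\eta\in\Omega'$ and let $\rho$ be an eigenvalue of $\bU$ of valuation $v(\alpha(\eta))$. Then $\rho-(\alpha\beta)(\eta)/\rho$ has the same valuation, so it equals $a\Delta_J(\eta)$ for some $a$ of valuation $-c$. For this $a$, $\rho$ is a root of the quadratic, and $\cR_a(\eta)=0$. This proves (3).

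\smallskip\noindent\emph{Step 3: no slope crosses the threshold.}
We use the Mittag-Leffler decomposition \cite[Proposition 2.2.6]{FvdP}. An analytic function on a closed disc with finitely many disjoint open discs $B$ removed is uniquely a sum $f_0+\sum f_B$, where $f_0$ is analytic on the closed disc and $f_B$ is analytic outside $B$ and vanishes at infinity. Its supremum norm is the maximum of those of the summands.

Apply this to $\cR_a$ and the maximal discs among the $B_x$. By uniqueness, $f_{B_x}$ can be computed on $\Omega\cap\overline B_x$, and $f_0$ can be computed after removing a residue disc of $\bD$. So these summands obey the bounds in (2). Let $\eta\in\Omega'$, so that $v(\eta-y)\ge V$. Then $v(f_0(\eta)-f_0(y))\ge V-O(K^2)$. Expanding $f_{B_x}$ in powers of $1/(\eta-x)$ gives
\[
v\bigl(f_{B_x}(\eta)-f_{B_x}(y)\bigr)\ge V+\Bigl(K+\frac{d_x}8\Bigr)-2\Bigl(K+\frac{d_x}{32}\Bigr)-O\bigl((K+\log(2+d_x))^2\bigr),
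\]
which is also at least $V-O(K^2)$. In both cases $V/K^2$ is as large as we please. By (1), $v(\cR_a(\eta)-\cR_a(y))>v(\cR_a(y))$, so $\cR_a$ has no zero on $\Omega'$.

By (3) and Lemma \ref{lem:matrix}(b), $v(\alpha(\eta))$ is not a slope of $P(\eta,\cdot)$ for any $\eta\in\Omega'$. Hence $f=P(\eta,T/\alpha(\eta))$ is a unit of $\mathcal O(\Omega')\langle T,T^{-1}\rangle$. The constant term of $T\partial_Tf/f$ is an analytic function on $\Omega'$ whose value at $\eta$ is the number of slopes less than $v(\alpha(\eta))$. It takes finitely many values, so it is constant. At $y$ it is $\mu y+O(1)$ by Lemma \ref{lem:classical}(c). Take $\tau=v(\alpha(\xi))$ and use \eqref{eq:delta-sigma}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:model}}\label{sub:end}
The assertion only becomes weaker as $C$ grows, and $\cK_0$ is compact. So it suffices to treat $\xi\equiv\xi_0\bmod h_{V+2}$, for one $V$ as in Proposition \ref{prop:move}. We choose $V$ large, then a constant $E$ large in terms of $V$ and $C_0$, and then $C$ large in terms of $E$.

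We claim that each of the intervals $[u-2E\Lambda,u-E\Lambda]$ and $[u+E\Lambda,u+2E\Lambda]$ contains a $y$ to which the proposition applies. Each contains at least $E\Lambda/h_{V+1}-1$ integers in the required residue class. For such $y$, every $x$ in \eqref{eq:good} lies in the range of (i) and exceeds $y$.

Suppose that \eqref{eq:good} fails because $l=\lambda(\xi-x)$ is too large. Then $l>2V$ and $|x-2u|\le32l+4E\Lambda$. By (i), $l=O(\sqrt E\Lambda)$ and $|x-2u|=O(E\Lambda)$, with absolute constants. A given $x$ excludes $O(l)$ values of $y$. By Lemma \ref{lem:elem}(a), the number of $y$ excluded in this way is
\[
O\bigl(\sqrt E\Lambda+E\Lambda V/h_{2V}\bigr).
\]
The same bound holds for failures caused by $\lambda(y-x)$, by (ii) applied to the positive integer $x-y$. For $V$ and then $E$ large, the total is less than $E\Lambda/h_{V+1}-1$. This proves the claim.

Let $(J_-,\tau_-)$ and $(J_+,\tau_+)$ be the resulting pairs. Fewer than $\mu u$ slopes lie below $\tau_-$, and more than $\mu u+1$ lie below $\tau_+$. Thus
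\[
\tau_-\le s_{\lceil\mu u\rceil}(k)<\tau_+.
\]
The difference $\sigma(\xi,J_\pm)-\sigma(\xi,u)$ involves only the $x$ within $O(\Lambda)$ of $\frac{p+1}pu$, $2u$ or $(p+1)u$. By (i) and Lemma \ref{lem:elem}(a) it is $O(\Lambda)$, with a constant independent of $C$. Hence $\tau_\pm=\sigma(\xi,u)+O(\Lambda)$, and the theorem follows.\qed

\end{document}
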